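\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\vO}{\mathcal{O}}
\newcommand{\vp}{\mathfrak{p}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

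\title{Subconvex bounds for $\mathrm{GL}_2\times\mathrm{GL}_1$ uniform in both conductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over any number field, we prove
$L(1/2,\pi\otimes\chi)\ll (MQ)^{\epsilon}\big(M^{1/8}Q^{3/8}+M^{1/4}Q^{(1+\theta)/4}\big)$
for every unitary cuspidal representation $\pi$ of $\mathrm{GL}_2$ and every unitary Hecke character $\chi$. Here $M$ and $Q$ are their analytic conductors and $\theta\le 7/64$ is an exponent towards the Ramanujan conjecture. Nothing is assumed about the central character, the common ramification or the archimedean parameters. Compared with the hybrid bounds of Blomer--Harcos and Yang, both exponents of $M$ are halved. The proof uses no amplifier. It bounds the number of large singular values of an operator attached to a Rankin--Selberg period.
\end{abstract}

\maketitle
\tableofcontents

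\section{Introduction}

\subsection{Statement of the Main Result}

Let $F$ be a number field with adele ring $\A$. Consider a unitary cuspidal representation $\pi$ of $\mathrm{GL}_2(\A)$ and a unitary Hecke character $\chi$, with analytic conductors
$$M=C(\pi),\qquad Q=C(\chi).$$
Let $\theta\in[0,7/64]$ be an admissible exponent towards the Ramanujan--Petersson conjecture for $\mathrm{GL}_2$ over $F$. The value $7/64$ is admissible by \cite{KS,BB}.

Wu \cite{Wu1} proved that $L(1/2,\pi\otimes\chi)\ll_{F,\pi,\epsilon}Q^{3/8+\theta/4+\epsilon}$, and made the dependence on $\pi$ explicit in \cite{Wu2}. Yang \cite[Theorem B]{Y1} removed $\theta$, and extended to number fields the hybrid bound of Blomer and Harcos \cite{BH}. For coprime conductors and bounded archimedean parameters, that bound reads
\begin{equation}\label{Old}
L(1/2,\pi\otimes\chi)\ll (MQ)^{\epsilon}\big(M^{1/4}Q^{3/8}+M^{1/2}Q^{1/4}\big).
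\end{equation}
We improve the dependence on $\pi$, in the full generality of Wu's theorem.

\begin{theorem}\label{Main}
For all $\pi$ and $\chi$ as above and all $\epsilon>0$,
$$L(1/2,\pi\otimes\chi)\ll_{F,\epsilon}(MQ)^{\epsilon}\Big(M^{\frac18}Q^{\frac38}+M^{\frac14}Q^{\frac{1+\theta}{4}}\Big).$$
\end{theorem}

Taking $\theta=7/64$ gives the following unconditional statements.

\begin{corollary}\label{Cor}
Up to a factor $O_{F,\epsilon}((MQ)^\epsilon)$, the value $|L(1/2,\pi\otimes\chi)|$ is at most
\begin{itemize}
\item[(1)] $M^{1/8}Q^{3/8}$ if $M\le Q^{25/32}$;
\item[(2)] $(MQ^2)^{3/16}$ if $M\le Q^{25/16}$;
\item[(3)] $M^{1/4}Q^{3/8}$ in all cases.
\end{itemize}
\end{corollary}

\begin{remark}
When the ramification of $\pi$ and $\chi$ is disjoint, $MQ^2$ is the size of $C(\pi\otimes\chi)$. Part (2) is then the Burgess bound in the total conductor, for an arbitrary central character. The theorem saves a further power when $Q^{\eta}\le M\le Q^{25/16-\eta}$ with $\eta>0$. At $M=Q^{25/32}$ the exponent of $MQ^2$ is $121/712=0.1699\ldots$
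\end{remark}

\begin{remark}
Improvements of \eqref{Old} were known in special cases.
\begin{itemize}
\item For certain $\pi$ of square conductor, Yang \cite{Y3} obtains $M^{3/16}Q^{3/8}$ when $M$ is a small power of $Q$.
\item For holomorphic forms over $\Q$ of prime level and trivial nebentypus, and $\chi$ of prime modulus, Khan proved the bounds $M^{1/2}+Q^{1/2}$ in \cite{Kh1} (see \cite{Y2} for number fields) and $(MQ)^{1/4}+M^{1/8+\theta/4}Q^{1/2}$ in \cite{Kh2}. The first is stronger than Theorem \ref{Main} only for $Q^{1-\theta}<M<Q^{1+\theta}$. The second, with $\theta=7/64$, is stronger only for $M>Q^{57/25}$.
\item For quadratic twists of holomorphic forms of squarefree level and trivial nebentypus, the cubic moment \cite{CI,PY} gives $(MQ)^{1/3}$. This is stronger only for $M<Q^{1/5}$.
\end{itemize}
\end{remark}

\begin{remark}
The natural goal for $M\le Q$ is the Weyl bound $(MQ^2)^{1/6+\epsilon}$, and we do not prove it. Theorem \ref{Main} reaches it only at $M\asymp Q$, and only if $\theta=0$. For fixed $\pi$ we recover Yang's exponent $3/8$ by a different method, but we do not lower it.
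\end{remark}

\subsection{Plan of the Paper}

Section 2 collects facts on heights, Eisenstein series, matrix coefficients and Whittaker functions. Section 3 explains the method and reduces Theorem \ref{Main} to a local and a global estimate. In Section 4 we choose test vectors and prove the local estimate. Section 5 bounds a local oscillatory operator, and Section 6 uses this bound to prove the global estimate.

\section{Some Preliminaries}

\subsection{Notations and Conventions}

Put $G=\mathrm{GL}_2$, with center $Z$ and upper Borel subgroup $B$, and $X=Z(\A)G(F)\backslash G(\A)$. We write
$$n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad \bar n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
The group $K_v$ is $\mathrm O_2$, $\mathrm U_2$ or $G(\vO_v)$. Absolute values are normalized, so that $|\cdot|_v$ is the square of the usual one at a complex place.

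At a finite place, $\vp=\varpi\vO_v$ is the maximal ideal and $q=q_v$ is its norm. We give $\vO_v$ and $\vO_v^\times$ mass $1$, and we take Whittaker models with respect to a character $\psi_v$ of conductor $\vO_v$. Using these characters in place of the components of a global one changes our integrals by factors of size $\asymp_F1$. Whittaker models carry the invariant norm $\|W\|^2=\int|W(a(y))|^2d^\times y$.

Let $\Pi=\pi\otimes\chi$, with central character $\omega=\omega_\pi\chi^2$. Put $M_v=C(\pi_v)$, $Q_v=C(\chi_v)$ and $N_v=C(\Pi_v)$. Then
\begin{equation}\label{Cond}
N_v\ll Q_v\max(M_v,Q_v).
\end{equation}
At finite places this holds with constant $1$ by \cite{BuH}, and at infinite places it follows from the definition.

Implied constants may depend on $F$. The notation $A\lle A'$ means $A\ll_\epsilon(MQ)^\epsilon A'$ for every $\epsilon>0$. Constants in local estimates are uniform in $v$, so their product over the ramified places is $\lle1$.

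\subsection{Heights}

Put $H(g)=\prod_v|\det g_v|_v\,\|(0,1)g_v\|_v^{-2}$, with the standard $K_v$-invariant norms. Let $\hgt(g)=\max_pH(pg)$, where $p$ runs over $B(F)\backslash G(F)$. Reduction theory gives $\hgt\gg1$, and the set $\{\hgt>Y\}\subset X$ has volume $O(1/Y)$. It also shows that, for a fixed compact $\Omega\subset\mathrm{PGL}_2(\A)$, the map $\Omega\to X$, $h\mapsto gh$, has fibers of size $O(\hgt(g))$. Hence
\begin{equation}\label{Cover}
\int_\Omega|\Theta(gh)|\,dh\ll\hgt(g)\int_X|\Theta| .
\end{equation}
For fixed $g$, let $\dist_v(p,p')=|\det(e,e')|_v/(\|e\|_v\|e'\|_v)\le1$, where $e,e'$ are the bottom rows of $pg,p'g$. By the product formula,
\begin{equation}\label{Prod}
\prod_v\dist_v(p,p')=\big(H(pg)H(p'g)\big)^{1/2}\qquad(p\ne p').
\end{equation}

\begin{lemma}\label{Count}
Let $\mathcal P=\{p:H(pg)\ge1/R\}$. Let $0<\sigma_v\le1$, with $\sigma_v=1$ for almost all $v$, and put $\sigma=\prod_v\sigma_v$. For each $p\in\mathcal P$, there are $O(R\sigma)$ points $p'\in\mathcal P$ with $p'\ne p$ and $\dist_v(p,p')\le\sigma_v$ for all $v$. In particular $|\mathcal P|\ll1+R$.
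\end{lemma}

\begin{proof}
Fix an archimedean place $v_0$. Any two of the points counted, $p$ included, satisfy $\dist_v\ll\sigma_v$, with constant $1$ at finite places. By \eqref{Prod} they satisfy $\dist_{v_0}\gg\sigma_{v_0}/(R\sigma)$. So either there is no $p'$, or $R\sigma\gg1$. A ball of radius $r\le1$ in $\mathbb P^1(F_{v_0})$ has measure $\asymp r$, and a packing argument gives the bound.
\end{proof}

\subsection{Eisenstein Series}

Let $E$ be the completed spherical Eisenstein series in $1\boxplus1$. We scale it so that its $\bar\psi$-Whittaker function is $\prod_vW_{E,v}$, where $W_{E,v}(a(\varpi^j))=(j+1)q^{-j/2}1_{j\ge0}$ at finite places. At an infinite place, $W_{E,v}(a(y))$ is $|y|^{1/2}$ times a Bessel function $K_0$, and is positive. The Fourier expansion shows that $E$ and each of its right derivatives are $O_\epsilon(\hgt^{1/2+\epsilon})$.

Let $I(s)$ be the space of smooth functions $f$ on $G(\A)$ with central character $\omega^{-1}$ and $f(n(x)a(y)g)=|y|^{1/2+s}f(g)$. Write $\|f\|^2=\int_K|f|^2$, and let $\Eis(f)$ be the associated Eisenstein series. Suppose that $\cF$ is a rapidly decreasing automorphic function with central character $\omega$, and that $0\neq f_{it}\in I(it)$ depends continuously on $t$. The spectral decomposition \cite{GJ} gives Bessel's inequality
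\begin{equation}\label{Bessel}
\int_\R\Big|\int_X\cF\,\Eis(f_{it})\Big|^2\frac{dt}{\|f_{it}\|^2}\ll\|\cF\|^2 .
\end{equation}

\subsection{Decay of Matrix Coefficients}

Let $\pr$ be the orthogonal projection of $L^2(X)$ onto the closed span of the characters $\mu\circ\det$ with $\mu^2=1$.

\begin{lemma}\label{Gap}
Let $S'$ be a finite set of places, and let $\cB\subset F_{S'}$ be a product of balls about $0$ of bounded radii. Let $t\in F_{S'}^\times$ with all $|t_v|\ge1$. If $\Theta\in L^2(X)$ is right $K_{S'}$-invariant, then
$$\Big\|\int_{\cB}n(tz)\Theta\,dz\Big\|^2\le O_\epsilon(1)^{|S'|}\big(\|\pr\Theta\|^2+|t|^{-1+2\theta+\epsilon}\|\Theta\|^2\big).$$
\end{lemma}

\begin{proof}
We may assume $\pr\Theta=0$. The spherical functions of the local components of generic automorphic representations are bounded by $\Xi_v^{1-2\theta}$, where $\Xi_v$ is the Harish-Chandra function \cite[\S2.9]{Wu1}. Moreover $\Xi_v(n(b))\ll_\epsilon(1+|b|)^{-1+\epsilon}$. Expand the square, insert these bounds with $b=t(z-z')$, and integrate.
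\end{proof}

\subsection{Mass in the Cusp}

Let $S_0$ be the set of places that are infinite or divide $6\,\mathrm{disc}(F)$. Let $S$ be the union of $S_0$ and the places where $\pi$ or $\chi$ ramifies.

\begin{lemma}\label{Cusp}
Let $\varphi\in\Pi$ have Whittaker function $\prod_vW_v$, where $W_v$ is the normalized spherical vector for $v\notin S$ and $\|W_v\|\ll1$ for $v\in S$. Suppose that $\varphi$ is fixed by a principal congruence subgroup whose level has norm $\ll(MQ)^{O(1)}$. Suppose also that the first order Sobolev norms of $W_v$ are $\ll(MQ)^{O(1)}$ for $v\mid\infty$. Then, for small $\epsilon>0$,
$$\int_X|\varphi|^2\hgt^{1+\epsilon}\ll_\epsilon(MQ)^{O(\epsilon)}.$$
\end{lemma}

\begin{proof}
Majorize $\hgt(g)^{1+\epsilon}$ by $\sum_pH(pg)^{1+\epsilon}$ and unfold. The result is
$$\ll L^S(1+\epsilon,\pi\times\tilde\pi)\prod_{v\in S}\int_{K_v}\int_{F_v^\times}|W_v(a(y)k)|^2|y|^\epsilon\,d^\times y\,dk .$$
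The $L$-value is $O_\epsilon(M^\epsilon)$ by \cite[Theorem 2]{Li}. At a finite place of level $\vp^j$, the integrand vanishes for $|y|>q^j$, so the local factor is at most $q^{j\epsilon}\|W_v\|^2$. At an infinite place, the integral with $|y|^\epsilon$ replaced by $|y|^{2/[F_v:\R]}$ is controlled by the first order Sobolev norm. H\"older's inequality finishes the proof.
\end{proof}

\subsection{Archimedean Newvectors}

Let $v\mid\infty$ and $n_v=[F_v:\R]$. For a function $V$ on $F_v^\times$, put $\cS_{\lambda,j}(V)=\sum_\partial\||y|^\lambda\partial V\|_{L^2(d^\times y)}$. Here $\partial$ runs over the monomials of degree $\le j$ in a basis of invariant vector fields.

Let $\sigma$ be $\pi_v$ or $\Pi_v$, and let $C=C(\sigma)$. Every $U\in C_c^\infty(F_v^\times)$ is the Kirillov function of a smooth vector $W^U$ of $\sigma$ \cite{JS}. The next lemma is a version of the analytic newvector theory of \cite{MV,JN}.

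\begin{lemma}\label{New}
Let $|\lambda|\le1/4$ and $|x|\le1/C$. Uniformly for $U$ in a bounded subset of $C_c^\infty(F_v^\times)$,
$$\int|W^U(a(y)w)|^4\frac{d^\times y}{|y|}\ll\frac1C,\qquad \cS_{\lambda,j}\big(W^U(a(\cdot)\bar n(x))-U\big)\ll_j(|x|C)^{1/n_v}.$$
In particular, the first order Sobolev norm of $W^U$ is $O(C)$.
\end{lemma}

\begin{proof}
Write $W^*(y)=\omega_\sigma^{-1}(y)W(a(y)w)$. For a unitary character $\mu$, the local functional equation is
$$\int W^*(y)\mu^{-1}(y)|y|^\lambda d^\times y=\pm\gamma(\tfrac12-\lambda,\sigma\otimes\mu)\int W(a(y))\mu(y)|y|^{-\lambda}d^\times y .$$
Since $\theta<1/4$, Stirling's formula shows that the gamma factor is $O_\lambda(C(\sigma\otimes\mu)^\lambda)$ for $\lambda\ge-1/4$. It has exactly this order for $|\lambda|\le1/4$. We also have $C(\mu)^{-2}\ll C(\sigma\otimes\mu)/C\ll C(\mu)^2$. Plancherel's formula now gives
$$\cS_{\lambda,j}\big((W^U)^*\big)\ll_{\lambda,j}C^\lambda\qquad(\lambda\ge-1/4).$$
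The first assertion follows from the case $\lambda=-1/4$ and Sobolev's embedding.

Next let $W=\bar n(x)W^U-W^U$, so that $W^*(y)=(\psi_v(-xy)-1)(W^U)^*(y)$. Use the functional equation in the other direction. For $|\lambda|\le1/4$ and some $j'\ge1$ depending on $j$, we get
$$\cS_{\lambda,j}(W(a(\cdot)))\ll C^\lambda\cS_{-\lambda,j'}(W^*)\ll C^\lambda\sum_{i=1}^{j'}|x|^{i/n_v}C^{-\lambda+i/n_v}.$$
This is the second assertion. Letting $x\to0$ bounds the derivatives along $\bar n$, and the derivatives along $B$ are explicit in the Kirillov model.
\end{proof}

\section{Outline of the Proof}

Let $\delta>0$ be a sufficiently small constant, depending only on $F$. Let $S_1$ be the set of places where $\chi$ is more ramified than $\pi$:
$$S_1=\{v\notin S_0:M_v<Q_v\}\cup\{v\in S_0:M_v\le\delta Q_v\},\qquad S_2=S\setminus S_1 .$$
Put
$$Q_1=\prod_{v\in S_1}Q_v,\qquad M_1=\prod_{v\in S_1}M_v,\qquad N=\prod_{v\in S_2}N_v .$$
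By \eqref{Cond},
\begin{equation}\label{NBound}
N\ll MQ/(M_1Q_1).
\end{equation}
We shall choose $\varphi\in\Pi$, an element $T\in F_{S_1}^\times$ with $|T_v|\asymp Q_v$, and a bounded, compactly supported kernel $k$ on $F_{S_1}^2$. We then form
$$\cF(g)=\iint k(z,u)\,\varphi(gn(Tz))\,E(gn(Tu))\,dz\,du .$$

\begin{proposition}\label{Est}
These data, and nonzero sections $f_s\in I(s)$ entire in $s$, can be chosen so that
\begin{equation}\label{LocalGoal}
\frac{|L(1/2+it,\Pi)|^4}{|L(1+2it,\omega)|^2}\lle\frac{NQ_1^3}{\|f_{it}\|^2}\Big|\int_X\cF\,\Eis(f_{it})\Big|^2\qquad(|t|\le1)
\end{equation}
and
\begin{equation}\label{GlobalGoal}
\|\cF\|^2\lle Q_1^{-3/2}\Big(N^{-1/2}+(M_1/Q_1)^{1/2-\theta}\Big).
\end{equation}
\end{proposition}

Here is the idea behind \eqref{GlobalGoal}. For fixed $g$, the function $x\mapsto\cF(gn(Tx))$ is the image of $z\mapsto\varphi(gn(Tz))$ under an operator $\cM$ built from $k$ and $E$. In effect $\cM$ is a matrix of order $Q_1$, with typical singular value $Q_1^{-1}$. We show that the sum of the fourth powers of its singular values also has the typical size, so that few of them are large.

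Now move $g$ by a bounded element at the places of $S_2$. This essentially fixes $E$, and hence $\cM$. But it carries $\varphi$ to about $N$ orthogonal vectors. By the spectral gap at $S_1$, up to about $(Q_1/M_1)^{1-2\theta}$ of them stay nearly orthogonal as functions of $z$. They cannot all lie near the few large singular directions of $\cM$, and this gives the saving.

\begin{proof}[Proof of Theorem \ref{Main}]
Put $\mathcal L(s)=L(1/2+s,\Pi)^4$ and $\mathcal E=M^{1/2}Q^{3/2}+MQ^{1+\theta}$. By Proposition \ref{Est}, \eqref{Bessel} and \eqref{NBound},
\begin{equation}\label{Mean}
\int_{-1}^1\frac{|\mathcal L(it)|\,dt}{|L(1+2it,\omega)|^2}\lle N^{1/2}Q_1^{3/2}+NQ_1^{1+\theta}M_1^{1/2-\theta}\ll\mathcal E .
\end{equation}
If $\omega|\cdot|^{2it_0}=1$ for some real $t_0$, put $P(s)=(s-it_0)^2/(s-it_0+1)^2$. Otherwise put $P=1$. The convexity bound gives $P(it)L(1+2it,\omega)^2\lle(1+|t|)$. Apply \eqref{Mean} to all the characters $\chi|\cdot|^{ij}$ with $j\in\mathbb Z$. For some $A=A(F)$ we obtain
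$$\int_\R|P(it)\mathcal L(it)|(1+|t|)^{-A}dt\lle\mathcal E .$$
For $\Re s_0=\epsilon$, Cauchy's formula gives
$$P(s_0)\mathcal L(s_0)=\frac1{2\pi i}\Big(\int_{(2)}-\int_{(0)}\Big)P(s)\mathcal L(s)\frac{e^{(s-s_0)^2}}{s-s_0}\,ds .$$
Hence $\mathcal L(s_0)\ll_\epsilon(MQ)^\epsilon\mathcal E(1+|s_0|)^A$. By the functional equation, the same bound holds for $\Re s_0=-\epsilon$, up to a factor $(MQ(1+|s_0|))^{O(\epsilon)}$. The Phragm\'en--Lindel\"of principle yields $\mathcal L(0)\lle\mathcal E$.
\end{proof}

\begin{remark}
Bounding a triple product period by the $L^2$-norm of a product of two forms is the method of Bernstein--Reznikov \cite{BR} and Michel--Venkatesh \cite{MV}. Translation by $n(T)$ goes back to Sarnak \cite{Sa} and is the basis of \cite{Wu1}. Here it has the effect of viewing $\pi$ as an oldform at the level of $\chi$, a device of Bykovskii \cite{By} that also underlies \cite{BH,Y1}.
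\end{remark}

\section{Choice of Test Vectors and Local Estimation}

\subsection{The Data}

For $v\in S\setminus S_0$, put $\rho_0=1_{\vO_v}$ and $\rho_1=\rho_2=\rho_3=1_{\vO_v^\times}$. For $v\in S_0$, fix a smooth function $0\le\rho_0\le1$ supported in $|x|\le\delta$, with $\rho_0(0)=1$, and put $\rho_1(z)=\rho_0(z-1)$, $\rho_2(u)=\rho_0(u-\frac12)$, $\rho_3=1$. The kernel is $k=\prod_{v\in S_1}k_v$, where
$$k_v(z,u)=\rho_1(z)\rho_2(u)\rho_3(z-u)\,\omega_{\pi,v}^{-1}(z)\,\chi_v\Big(\frac1u-\frac1z\Big).$$
For finite $v\in S_1$, choose any $T_v$ with $|T_v|=Q_v$. For infinite $v\in S_1$, define $T_v$ by $\chi_v(\exp h)=\psi_v(-T_vh)$, so that $|T_v|\asymp Q_v$. Choose $\tau\in F_{S_1}^\times$ with $|\tau_v|=M_v$, and put $\tau_v=1$ for $v\notin S_1$. Note that $|\tau_v|\le|T_v|$ for $v\in S_1$.

Let $\sigma_v=\pi_v$ for $v\in S_1$ and $\sigma_v=\Pi_v$ for $v\in S_2$. We define $W_v^0$ in the Whittaker model of $\sigma_v$.
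\begin{itemize}
\item If $v$ is finite, $W_v^0$ is the newvector with $W_v^0(1)=1$. It is fixed by $n(\vO_v)$, by $a(\vO_v^\times)$, and by $\bar n(x)$ for $|x|\le1/C(\sigma_v)$.
\item If $v$ is infinite, $W_v^0=W^U$. Here $U\ge0$ is fixed, $U(1)=1$, and $U$ is supported in $1/2\le|y|\le2$.
\end{itemize}
Let $(x,t)$ be uniformly distributed in $\vO_v\times\vO_v^\times$ if $v$ is finite, and in $\{|x|\le\delta,\ |t-1|\le\delta\}$ if $v$ is infinite. Let $db$ be the distribution of $b=\bar n(x)a(t)$ if $v\in S_1$, and of $b=n(x)a(t)$ if $v\in S_2$. Put
\begin{equation}\label{Smooth}
W_v=\int a(\tau_v)\,b\,a(\tau_v)^{-1}W_v^0\,db .
\end{equation}
At finite places $W_v=W_v^0$. At infinite places of $S_2$ we have $W_v=W^{U'}$, where $U'\to U$ in $C_c^\infty$ as $\delta\to0$.

Let $\varphi\in\Pi$ have the components $(\chi_v\circ\det)W_v$ at $v\in S_1$ and $W_v$ at $v\in S_2$, and the normalized spherical vector elsewhere. Define $\varphi^0$ in the same way from the $W^0_v$.

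Finally let $f_s=\prod_vf_{s,v}$ be spherical with $f_{s,v}(1)=1$ outside $S$. For $v\in S$ it is supported on one open cell, where
$$f_{s,v}(wn(x))=\rho_0(x)\quad(v\in S_1),\qquad f_{s,v}(\bar n(x))=\rho_0(\nu_vx)\quad(v\in S_2),$$
with $|\nu_v|=N_v$. Then $\|f_{it,v}\|^2\asymp1$ for $v\in S_1$, and $\|f_{it,v}\|^2\asymp N_v^{-1}$ for $v\in S_2$.

Rankin--Selberg unfolding and analytic continuation give
\begin{equation}\label{RS}
\int_X\cF\,\Eis(f_s)=c\,\frac{L^S(1/2+s,\Pi)^2}{L^S(1+2s,\omega)}\prod_{v\in S}\Psi_v(s),\qquad |c|^{\pm1}\lle1,
\end{equation}
for $\Re s=0$. The local integrals $\Psi_v$ are written out below; they converge absolutely for $\Re s>\theta-1/2$. From now on $s=it$ with $|t|\le1$, and we omit the subscript $v$ from functions. The symbol $o(1)$ refers to $\delta\to0$ and is uniform in $\pi$ and $\chi$.

\subsection{Places in $S_2$}

Here
$$\Psi_v(s)=\int\rho_0(\nu_vx)\int W(a(y)\bar n(x))\,W_E(a(y)\bar n(x))\,|y|^{s-1/2}d^\times y\,dx .$$
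If $v$ is finite, the inner integral is independent of $x$. It equals $L_v(1/2+s,\Pi)^2$, divided by $L_v(1+2s,\omega)$ if $\Pi_v$ is unramified. Its size is $\asymp1$.

If $v$ is infinite, Lemma \ref{New} shows that $W(a(y)\bar n(x))=U(y)+o(1)$ in the norm $\cS_{-1/4,0}$. The rest of the integrand is $W_E(a(y))|y|^{s-1/2}+o(1)$ in the norm $\cS_{1/4,0}$, in which it is bounded. So the inner integral is $\int U(y)W_E(a(y))|y|^{s-1/2}d^\times y+o(1)$, and its real part is $\gg1$. In both cases
\begin{equation}\label{Psi2}
|\Psi_v(s)|\gg N_v^{-1}.
\end{equation}

\subsection{Places in $S_1$}

Here $\Psi_v(s)=\iiint\rho_0(x)k(z,u)\,\mathcal I(z+x/T,u+x/T)\,dx\,dz\,du$, where
$$\mathcal I(z,u)=\int W(a(y)wn(Tz))\,W_E(a(y)wn(Tu))\,\chi(y)|y|^{s-1/2}d^\times y .$$
Use the identity $wn(b)=b\cdot n(-1/b)a(b^{-2})\bar n(1/b)$. Put $\eta=1/u-1/z$ and replace $y$ by $T^2y/\eta$. This gives
\begin{equation}\label{Gauss}
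\mathcal I(z,u)=\omega(T)\,\omega_\pi(z)\chi^{-1}(\eta)\,|T^2/\eta|^{s-1/2}\,\mathcal G(V),\qquad \mathcal G(V)=\int\chi(y)\psi(Ty)V(y)\,d^\times y,
\end{equation}
with
$$V(y)=W\Big(a\Big(\frac y{\eta z^2}\Big)\bar n\Big(\frac1{Tz}\Big)\Big)\,W_E\Big(a\Big(\frac y{\eta u^2}\Big)\bar n\Big(\frac1{Tu}\Big)\Big)|y|^{s-1/2}.$$
The phase $\omega_\pi(z)\chi^{-1}(\eta)$ cancels that of $k$. The shift by $x/T$ does not change this phase at a finite place, and multiplies it by $1+o(1)$ at an infinite place.

Let $v$ be finite. The two matrices $\bar n$ act trivially, because $M_v\le Q_v$. Since $V$ is $\vO_v^\times$-invariant, only $|y|=1$ contributes to $\mathcal G(V)$. Thus $\mathcal G(V)$ is $V(1)$ times a Gauss sum of size $\asymp Q_v^{-1/2}$. If $v\notin S_0$, then $z,u,\eta$ are units and $V(1)=1$; also the support of $k$ has measure $\asymp1$, as $q\geq5$. If $v\in S_0$, then $(z,u,\eta)$ is close to $(1,\frac12,1)$ and $V(1)=W_E(a(4))>0$.

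Let $v$ be infinite. In logarithmic coordinates, the phase of $\chi(y)\psi(Ty)$ has derivative $T(y-1)$. Its only critical point is $y=1$, and it is nondegenerate. Stationary phase near $1$ and integration by parts elsewhere give
$$\mathcal G(V)\ll Q_v^{-1/2}\sum_{\deg\partial\le j}\|\partial V\|_{L^1(d^\times y)}$$
for an absolute $j$. Put $V_0(y)=U(y)W_E(a(4y))|y|^{s-1/2}$. Since $Q_v\ge1/\delta$ is large, stationary phase also gives $|\mathcal G(V_0)|\asymp Q_v^{-1/2}$, with constants independent of $\delta$.

By \eqref{Smooth}, Lemma \ref{New} and $M_v\le\delta Q_v$, the first factor of $V$ is $U+o(1)$ in $\cS_{-1/4,j}$. The remaining factor is $W_E(a(4y))|y|^{s-1/2}+o(1)$ in $\cS_{1/4,j}$. Hence $\mathcal G(V)=(1+o(1))\mathcal G(V_0)$.

In every case \eqref{Gauss} yields
\begin{equation}\label{Psi1}
|\Psi_v(s)|\gg Q_v^{-3/2}.
\end{equation}
Combining \eqref{RS}, \eqref{Psi2} and \eqref{Psi1} proves \eqref{LocalGoal}.

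\section{A Local Operator Bound}

In this section we fix $v\in S_1$ and drop it from the notation; in particular $Q=Q_v$. Define
$$\mathcal K(u,u';x,x')=\rho_0(x)\rho_0(x')\int k(z-x,u-x)\,\overline{k(z-x',u'-x')}\,dz,$$
and put $\mathfrak m(u,u')=\min(Q,|u-u'|^{-1})$.

\begin{proposition}\label{Op}
\begin{itemize}
\item[(1)] Fix either $u$ or $z$. The $L^2$-operator with kernel $k(z-x,u-x)$ in the other two variables has norm $O(Q^{-1/2})$.
\item[(2)] For $\phi_1,\phi_2\in L^2(F_v^2)$,
$$\int\mathcal K(u,u';x,x')\phi_1(u,u')\phi_2(x,x')\ll_\epsilon Q^{-3/2+\epsilon}\,\|\mathfrak m^{1/2}\phi_1\|\,\|\phi_2\| .$$
\end{itemize}
\end{proposition}

Write $A=u-z$, $B=x-z$ and $D=u-x$. Apart from the cutoffs, $k(z-x,u-x)$ is $\omega_\pi^{-1}(-B)\chi(A/BD)$. So, up to bounded multipliers, the operators in (1) are convolutions with $\rho_1(\omega_\pi\chi)^{-1}$ and $\rho_2\chi^{-1}$. Both characters have conductor $\asymp Q$. The Fourier transforms of these functions are Gauss integrals of size $O(Q^{-1/2})$, which proves (1). The rest of the section proves (2).

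\subsection{The Phase}

Define $A',B',D'$ in the same way from $u',x',z$. On the support of the integrand, all six quantities have size $\asymp1$; they are units if $v\notin S_0$. The oscillating part of the integrand is
$$\chi\Big(\frac{AB'D'}{A'BD}\Big)\,\omega_\pi\Big(\frac{B'}B\Big).$$
Let $\Phi$ be a local branch of $\log(AB'D'/A'BD)$. Put $r=u'-u$, $s=x'-x$, $c=1/B-1/A=D/AB$ and $c'=1/B'-1/A'$. Direct computation gives
\begin{equation}\label{Der}
\Phi_z=c-c'=\frac s{BB'}-\frac r{AA'},\qquad\Phi_{zz}=\frac{2cr}{AA'}+\Big(c+c'+\frac2{A'}\Big)\Phi_z,
\end{equation}
\begin{equation}\label{Jac}
J:=\det\frac{\partial(\Phi_u,\Phi_{u'},\Phi_z)}{\partial(x,x',z)}
=\det\begin{pmatrix}-D^{-2}&0&A^{-2}\\0&D'^{-2}&-A'^{-2}\\-B^{-2}&B'^{-2}&\Phi_{zz}\end{pmatrix}
=-\frac{\Phi_{zz}-(c+c')\Phi_z}{(DD')^2}.
\end{equation}

Consider a region where $\max(|r|,|s|)\asymp|\ell|$, with equality at finite places. Set
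$$r=\ell r_1,\quad s=\ell s_1,\quad y=(u,r_1),\quad y'=(x,s_1),\quad\Phi_1=\ell^{-1}\big(\Phi+\lambda\log(B'/B)\big).$$
The parameter $\lambda$ accounts for $\omega_\pi$. Since $C(\omega_\pi)\ll M_v$, with constant $1$ at finite places, we shall have $\lambda\in\vp$ if $v\notin S_0$, and $|\lambda|\ll\delta$ if $v\in S_0$.

The derivatives of $\Phi_1$ in $(y,y',z)$ are bounded uniformly in $\ell$. If $v\notin S_0$, they are rational functions with integral coefficients and unit denominators. Let $J_1=\det\partial(\partial_y\Phi_1,\partial_z\Phi_1)/\partial(y',z)$. For $\lambda=0$ this equals $J/\ell$.

If $\partial_z\Phi_1$ is small, then \eqref{Der} forces $|r_1|\asymp|s_1|\asymp1$. So \eqref{Der} and \eqref{Jac} give
\begin{equation}\label{Nondeg}
\partial_z\Phi_1\text{ is sufficiently small}\quad\Longrightarrow\quad|\partial_z^2\Phi_1|\asymp|J_1|\asymp1 .
\end{equation}
For $v\notin S_0$ the precise statement is that $\partial_z^2\Phi_1$ and $J_1$ are units whenever $\partial_z\Phi_1\in\vp$.

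On our region $\mathfrak m\gg|\ell|^{-1}$, provided that $|\ell|\gg1/Q$. The norm of the original bilinear form is $|\ell|$ times that of the rescaled one. It is therefore enough to show that
\begin{equation}\label{Resc}
\text{the rescaled form on }L^2(dy)\times L^2(dy')\text{ has norm }\ll_\epsilon Q^\epsilon(Q|\ell|)^{-3/2}.
\end{equation}

\subsection{Archimedean Places}

Apply a smooth dyadic partition of unity in $(r,s)$, with $O(\log Q)$ pieces. The piece where $\max(|r|,|s|)\ll1/Q$ has norm $O(1/Q)$ by Schur's test. This is acceptable, because $\mathfrak m\asymp Q$ there.

On any other piece, the rescaled kernel is $\int\psi(\Lambda\Phi_1)\mathfrak a\,dz$ with $|\Lambda|\asymp Q|\ell|$. The amplitude $\mathfrak a$ has bounded support and bounded derivatives. By \eqref{Nondeg} and stationary phase in $z$, this kernel is $O(|\Lambda|^{-2})$ plus a bounded number of terms $|\Lambda|^{-1/2}\psi(\Lambda\tilde\Phi(y,y'))\tilde{\mathfrak a}(y,y')$. In each term, $\det\partial_y\partial_{y'}\tilde\Phi=J_1/\partial_z^2\Phi_1$ has size $\asymp1$.

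H\"ormander's theorem \cite[Ch.~IX, \S1.1]{St} states that an oscillatory integral operator on $\R^n$ with frequency $L$, smooth compactly supported amplitude and nondegenerate mixed Hessian has norm $O(L^{-n/2})$. With $n=2n_v$, it supplies a further factor $|\Lambda|^{-1}$. This proves \eqref{Resc}.

\subsection{Finite Places: Stationary Phase}

Let $Q=q^n$. By part (1) with $z$ fixed, $\mathcal K$ has norm $O(1/Q)$. This settles the region $|r|\le1/Q$, so we may assume that $\phi_1$ vanishes there. Split the rest according to $\max(|r|,|s|)=q^{-l}$, with $0\le l<n$. Each piece is a union of at most two product sets in $(r,s)$. Put $\ell=\varpi^l$ and $e=n-l$. The goal \eqref{Resc} is the bound $Q^\epsilon q^{-3e/2}$.

Suppose first that $v\notin S_0$ and $e\ge2$. The domain of integration is a union of residue classes modulo $\vp$. On each class the integrand is a constant times $\psi(\Lambda\Phi_1)$, with $|\Lambda|=q^e$. Put $m=\lfloor e/2\rfloor$ and split $y,y',z$ into cosets modulo $\vp^m$. We have $3m\ge e$, and $v$ is unramified with residue characteristic at least $5$. So on each product of cosets we may replace $\Phi_1$ by its Taylor polynomial of degree $2$. The quadratic term contributes nothing if $e=2m$. If $e=2m+1$, it depends only on the variables modulo $\vp^{m+1}$.

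For a coset $y_0$ and $\xi\in(\vO/\vp^m)^2$, let $P_{y_0,\xi}$ be the orthogonal projection onto the following space: functions supported on $y_0$ that equal $\psi(-\Lambda\xi\cdot y)$ times a function of $y$ modulo $\vp^{e-m}$. These projections are mutually orthogonal.

A product of cosets $(y_0,y_0',z_0)$ contributes only if $\partial_z\Phi_1\equiv0\pmod{\vp^m}$. Its contribution is then at most
\begin{equation}\label{Block}
q^{-3e/2}\,\|P_{y_0,\partial_y\Phi_1}\phi_1\|\,\|P_{y_0',\partial_{y'}\Phi_1}\phi_2\| .
\end{equation}
For $e=2m$, the factor $q^{-3m}$ is the trivial one from the volumes. For $e=2m+1$ we gain two more factors by \eqref{Nondeg}. The integral over $z$ is a quadratic Gauss sum and gives $q^{-1/2}$. What remains is, up to multipliers of modulus one, a Fourier transform on $\Fq^2$ for a bilinear form of determinant $J_1/\partial_z^2\Phi_1\ne0$. It gives $q^{-1}$.

Fix $(y_0,\xi)$. The system $\partial_y\Phi_1\equiv\xi$, $\partial_z\Phi_1\equiv0$ in $(y',z)$ has bounded degree, and its solutions modulo $\vp$ are nonsingular by \eqref{Nondeg}. By B\'ezout's theorem and Hensel's lemma, it has $O(1)$ solutions modulo $\vp^m$. The same holds with $y$ and $y'$ interchanged, since the Jacobian matrix is transposed. Thus each projection occurs $O(1)$ times in \eqref{Block}, and Cauchy--Schwarz proves \eqref{Resc}.

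Now let $v\in S_0$ be finite. We may assume that $e$ is large. Take $m=\lceil e/2\rceil+O(1)$, so that the integrand is a constant times an additive character on each product of cosets. Use the projections onto these characters. The congruences now hold modulo $\vp^{e-m}$. By \eqref{Nondeg}, compactness and the inverse function theorem, they still have $O(1)$ solutions modulo $\vp^m$. The trivial factor $q^{-3m}$ then gives \eqref{Resc}.

It remains to treat $v\notin S_0$ and $e=1$. All variables then live in $\Fq$. With counting measures, we must bound by $O(q^{3/2+\epsilon})$ the norm of a $q^2\times q^2$ matrix, restricted to $r_1\ne0$. Below, $\psi_0$ denotes a nontrivial additive character of $\Fq$.

\subsection{The Case $e=1$, $n\ge2$}

Here $\omega_\pi(B'/B)=1$. For $u\ne x$ the matrix entry is
$$\sum_{z\ne u,x}\psi_0(r_1\xi+s_1\eta),\qquad\xi=\frac1D-\frac1A,\quad\eta=\frac1B-\frac1D .$$
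The $O(q^3)$ entries with $s_1=0$ and $r_1\ne0$ are $O(1)$, so they contribute $O(q^{3/2})$. We may therefore assume $\phi_2(x,0)=0$.

Let $\hat\phi_1,\hat\phi_2$ be the unitary Fourier transforms in $r_1,s_1$. The bilinear form is $q\sum_{u,x,z}\hat\phi_1(u,\xi)\hat\phi_2(x,\eta)$. As $z$ varies, $\eta$ takes once each value other than $-1/D$ and $-2/D$. Moreover $1/\xi=\eta D^2+2D$. Put $\phi_3(u,t)=\hat\phi_1(u,1/t)$ and $\phi_3(u,0)=0$. The form becomes
$$q\sum_{u,x,\eta}\phi_3(u,\eta D^2+2D)\hat\phi_2(x,\eta)-q\sum_{u\ne x}\phi_3(u,D)\hat\phi_2(x,-1/D).$$
The second term is at most $q\|\phi_1\|\|\phi_2\|$ in absolute value. In the first, take the Fourier transform of $\phi_3$ in both variables and that of $\phi_2$ in $x$. It becomes
$$q\sum_h\sum_{t,D\ne0}b_h(t)\,c_h(-tD^2)\,\psi_0((2t+h)D),$$
where $\sum_h\|b_h\|^2\le\|\phi_1\|^2$ and $\sum_h\|c_h\|^2=\|\phi_2\|^2$.

Write $t=\nu\alpha^2$ and $D=\beta/\alpha$, where $\nu$ represents one of the two square classes. The summand is $b_h(\nu\alpha^2)c_h(-\nu\beta^2)\psi_0(\beta(2\nu\alpha+h/\alpha))$. The map $\alpha\mapsto2\nu\alpha+h/\alpha$ is at most two-to-one. By Cauchy--Schwarz and Plancherel, the inner sum is $O(q^{1/2}\|b_h\|\|c_h\|)$. This gives the norm bound $O(q^{3/2})$.

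\subsection{The Case $n=1$}

Here $\pi$ is unramified, and we view $\chi$ as a nontrivial character of $\Fq^\times$. The matrix is
$$\sum_z\kappa(u-z,x-z)\overline{\kappa(u'-z,x'-z)},\qquad\kappa(u,x)=\chi(u)\bar\chi(x)\bar\chi(u-x).$$
Let $g(\bar\chi)$ be the Gauss sum. Substituting $u=xy$ gives
$$\hat\kappa(\xi,\eta):=\sum_{u,x}\kappa(u,x)\psi_0(u\xi+x\eta)=g(\bar\chi)\sum_y\chi(y)\bar\chi(y-1)\chi(\xi y+\eta).$$
This is $O(q)$ by Weil's bound.

After unitary Fourier transforms in $(u,u')$ and $(x,x')$, the matrix splits into blocks indexed by $h\in\Fq$. The block $h$ has entries $q^{-1}\hat\kappa(\xi,\eta)\overline{\hat\kappa(\xi+h,\eta-h)}$. The entries on any bounded number of lines in the $(\xi,\eta)$-plane contribute $O(q^{3/2})$ to the norm, so we may discard them. Up to multipliers of modulus one, the block is then $q\,\mathcal C_h$, where
$$\mathcal C_h(\xi,\eta)=\mathsf h\Big(\frac\xi\eta\Big)\,\overline{\mathsf h\Big(\frac{\xi+h}{\eta-h}\Big)},\qquad\mathsf h(t)=q^{-1/2}\sum_y\chi(y)\bar\chi(y-1)\chi(ty+1).$$
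We need the bound $O(q^{1/2+\epsilon})$ for each $\mathcal C_h$.

The Mellin transform of $\mathsf h$ at $\mu$ is a product of two Jacobi sums, proportional up to sign to $g(\mu)^2g(\chi\bar\mu)g(\bar\chi\bar\mu)$. Thus $\mathsf h(-t)$ is, up to a constant of modulus one, the normalized hypergeometric sum with parameters $(1,1;\chi,\bar\chi)$. By \cite[Theorem 8.4.2]{Ka}, $\mathsf h$ is therefore, up to that constant, the trace function of a sheaf $\mathscr H$ with the following properties.
\begin{itemize}
\item It is lisse of rank $2$ on $\mathbb P^1\setminus\{0,-1,\infty\}$, pure of weight $0$ and geometrically irreducible.
\item Its local monodromy is a nontrivial unipotent at $0$ and at $-1$, and is not scalar at $\infty$.
\end{itemize}
In particular, its geometric monodromy group contains $\mathrm{SL}_2$.

\subsubsection{The block $h=0$}
Since $\phi_1(u,u)=0$, the component of $\phi_1$ in this block has sum zero over $\xi$. So we may replace $\mathcal C_0$ by $|\mathsf h(\xi/\eta)|^2-1$. This is a multiplicative convolution with the trace function of $\mathrm{End}^0\mathscr H$, which is geometrically irreducible of rank $3$. Its eigenvalues are $O(q^{1/2})$ by Deligne's theorem \cite{De}.

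\subsubsection{The blocks $h\ne0$}
After scaling, $h=1$. On the complement of the lines $\xi\in\{0,-1\}$, $\eta\in\{0,1\}$ and $\xi+\eta=0$, the function $\mathcal C=\mathcal C_1$ is the trace function of a lisse sheaf $\mathscr C$ of rank $4$ and weight $0$. Extend both by zero.

Fix $\eta\ne0,1$. The monodromy at $\xi=0$ is non-scalar on the first tensor factor and trivial on the second. So the monodromy group contains $\mathrm{SL}_2\times1$, and the fiber $\mathscr C_\eta$ is geometrically irreducible. It is ramified at $\xi=-\eta$, so distinct values of $\eta$ give non-isomorphic sheaves. The same holds for the fibers with $\xi$ fixed, using the monodromy at $\eta=0$.

Call a complex $\mathscr A$ on the affine line \emph{admissible} if it is mixed of weight $\le0$, if $\mathcal H^i\mathscr A=0$ for $i\ge2$, and if $\mathcal H^1\mathscr A$ has finite support. Its trace function is $O(q^{1/2})$ times the largest total dimension of a stalk. Put
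$$\mathscr A'=Rp_{2!}(p_1^*\mathscr A\otimes\mathscr C)[1](1/2).$$
The trace function of $\mathscr A'$ is obtained from that of $\mathscr A$ by applying the kernel $-q^{-1/2}\mathcal C$.

We claim that $\mathscr A'$ is admissible. It has weight $\le0$ by \cite{De}. The stalk of $\mathcal H^i\mathscr A'$ at $\eta$ is $H^{i+1}_c(\mathscr A\otimes\mathscr C_\eta)$. By the hypercohomology spectral sequence, this vanishes for $i\ge2$, and for $i=1$ it is a quotient of $H^2_c(\mathcal H^0\mathscr A\otimes\mathscr C_\eta)$. The last group vanishes unless $\mathscr C_\eta^\vee$ is a generic constituent of $\mathcal H^0\mathscr A$, which happens for only finitely many $\eta$. This proves the claim. The same argument applies to the adjoint kernel.

Start from the admissible skyscraper complex in degree $1$ whose trace function is $-q^{1/2}$ at a single point. Apply the two transforms alternately, $2j$ times in all. By \cite[Theorem 6.8]{QST}, pullback, tensor product and $Rp_!$ increase complexity by bounded factors, so all the stalks have dimension $O_j(1)$. Hence every entry of $q^{-j}(\mathcal C\mathcal C^*)^j$ is $O_j(1)$. Taking the trace gives $\|\mathcal C\|^{2j}\ll_jq^{j+1}$. As $j$ is arbitrary, $\|\mathcal C\|\ll_\epsilon q^{1/2+\epsilon}$. This completes the proof of Proposition \ref{Op}. \qed

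\section{Global Estimation}

Write $\rho_0$ also for the product of the local functions $\rho_0$ over $S_1$. Let $\cB\subset F_{S_1}$ be a product of balls about $0$ of bounded radii, equal to $\vO_v$ for $v\notin S_0$. Choose it to contain all $z$ and $u$ for which $\rho_0(x)k(z-x,u-x)\ne0$ for some $x$. For a bounded function $\beta$ on $\cB$, define $\cM_\beta:L^2(\cB)\to L^2(F_{S_1})$ by
$$\cM_\beta\alpha(x)=\rho_0(x)\iint k(z-x,u-x)\alpha(z)\beta(u)\,dz\,du .$$
Norms of tensor products multiply. So Proposition \ref{Op} holds over $F_{S_1}$, with $Q_1$ in place of $Q_v$, with $\mathfrak m=\prod_v\mathfrak m_v$, and with $\lle$ in place of $\ll$.

\subsection{Singular Values}

\begin{lemma}\label{Sing}
Let $g\in G(\A)$, and suppose $|\beta(u)|\le\hgt(gn(Tu))^{1/2}$ on $\cB$. Then for every positive trace class operator $\varrho$ on $L^2(\cB)$,
$$\tr(\cM_\beta^*\cM_\beta\varrho)\lle Q_1^{-2}\hgt(ga(T))\tr\varrho+Q_1^{-3/2}\|\varrho\|_{\HS}.$$
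\end{lemma}

\begin{proof}
Put $g'=ga(T)$, so that $gn(Tu)=g'n(u)a(T)^{-1}$. Let $(c_v,d_v)$ be the bottom row of $pg'$ at $v$, scaled to have norm $1$. For $u\in\cB$, the height $H(pgn(Tu))$ equals
\begin{equation}\label{Poisson}
H(pg')\prod_{v\in S_1}Q_v^{-1}\max\big(Q_v^{-1},|c_vu_v+d_v|\big)^{-2},
\end{equation}
up to a bounded factor at each place of $S_1$.

For each $u$, choose $p=p(u)$ maximizing this height. Sort the points $u$ according to the dyadic sizes $R$ of $1/H(pg')$ and $r_v$ of $\max(Q_v^{-1},|c_vu_v+d_v|)$. Since $\hgt\gg1$, we have $R\lle Q_1$. By \eqref{Prod}, at most one $p$ has $H(pg')>1$. So the number of nonempty classes is $\lle1$. The square root of $\tr(\cM_\beta^*\cM_\beta\varrho)$ is a seminorm in $\beta$, so we may assume that $\beta$ is supported on one class.

Put $r=\prod_vr_v$ and $Y=1/(RQ_1r^2)$. Write $\beta=\sum_p\beta_p$ according to the value of $p(u)$. By \eqref{Poisson}, $|\beta_p|^2\lle Y$. The support of $\beta_p$ lies in a product of balls of radii $O(r_v)$. By Lemma \ref{Count}, there are $O(1+R)$ terms. Decompose
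$$\cM_\beta\cM_\beta^*=\sum_p\cM_{\beta_p}\cM_{\beta_p}^*+\sum_{p\ne p'}\cM_{\beta_p}\cM_{\beta_{p'}}^*=\mathcal Y_0+\mathcal Y_1 .$$
By Proposition \ref{Op}(1),
$$\|\mathcal Y_0\|\lle Q_1^{-1}\sum_p\|\beta_p\|_{L^1}^2\lle Q_1^{-1}(1+R)Yr^2\ll Q_1^{-2}\hgt(g').$$

The kernel of $\mathcal Y_1$ is $\iint\mathcal K(u,u';x,x')\phi_1(u,u')\,du\,du'$, where $\phi_1=\sum_{p\ne p'}\beta_p\otimes\bar\beta_{p'}$. If $\phi_1\ne0$, then $R\gg1$ by \eqref{Prod}, and so the support of $\beta$ has measure $\lle Rr$.

Fix $u$ in this support, and dyadic numbers $Q_v^{-1}\le\sigma_v\ll1$. Consider the points $u'$ of the support with $p(u')\ne p(u)$ and $|u_v-u_v'|\le\sigma_v$ for all $v\in S_1$. They satisfy $\dist_v(p(u),p(u'))\ll\max(r_v,\sigma_v)$, the distances being taken at $g'$. By Lemma \ref{Count}, there are $\lle R\prod_v\max(r_v,\sigma_v)$ possible values of $p(u')$. Each accounts for a set of measure $\lle\prod_v\min(r_v,\sigma_v)$. So these points $u'$ have total measure $\lle Rr\prod_v\sigma_v$. Summing over $(\sigma_v)$ and integrating over $u$, we get
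$$\|\mathfrak m^{1/2}\phi_1\|^2\lle Y^2(Rr)^2=(Q_1r)^{-2}\lle1 .$$
Proposition \ref{Op}(2) now gives $\|\mathcal Y_1\|_{\HS}\lle Q_1^{-3/2}$.

The operators $\cM_\beta^*\cM_\beta$ and $\cM_\beta\cM_\beta^*$ have the same nonzero eigenvalues. By the min-max principle, the positive part of $\cM_\beta^*\cM_\beta-\|\mathcal Y_0\|$ has Hilbert--Schmidt norm at most $\|\mathcal Y_1\|_{\HS}$. The lemma follows.
\end{proof}

\subsection{Near Orthogonality of Translates}

Let $d\xi$ be the uniform probability measure on $\{\xi\in F_{S_2}:|\xi_v|\le1\text{ for all }v\}$. Put
$$\alpha_{g,\xi}(z)=\varphi(gn(Tz)\bar n(\xi))\quad(z\in\cB),\qquad\varrho_g=\int\langle\,\cdot\,,\alpha_{g,\xi}\rangle\alpha_{g,\xi}\,d\xi .$$

\begin{lemma}\label{Gram}
We have $\displaystyle\int_X\|\varrho_g\|_{\HS}^2\,dg\lle N^{-1}+(M_1/Q_1)^{1-2\theta}$.
\end{lemma}

\begin{proof}
Let $\varphi^2=a(\tau)^{-1}\varphi^0$, and let $\varphi^1=\int b\varphi^2\,db$ be its average over the places of $S_2$. By \eqref{Smooth}, $\varphi=\int\chi^{-1}(\det b)\,a(\tau)b\,\varphi^1db$, where the average is now over the places of $S_1$. Lemma \ref{Cusp} applies to $\varphi^1$ and $\varphi^2$; in particular their norms are $\lle1$.

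Let $\Omega=\prod_v\Omega_v\subset\mathrm{PGL}_2(\A)$ be a fixed, sufficiently large, left $K$-invariant compact set, with $\Omega_v=\mathrm{PGL}_2(\vO_v)$ at finite places. For $v\in S_1$, take $x$ uniform in $|x|\le1$. The distribution of $n(x)b$ is then $O(1)$ times Haar measure on $\Omega_v$. For $v\in S_2$, the same is true of $\bar n(\xi_v)b$.

\emph{Step 1: reduction to spherical functions.} The operator $\varrho_g$ has the same Hilbert--Schmidt norm as the Gram kernel $\langle\alpha_{g,\xi},\alpha_{g,\xi'}\rangle$ on $L^2(d\xi)$. For $c\in L^2(d\xi)$, put $\varphi_c=\int c(\xi)\bar n(\xi)\varphi^1d\xi$. Apply Cauchy--Schwarz in $b$. Then average over the shifts $z\mapsto z+\tau x/T$ with $|x_v|\le1$, enlarging $\cB$ to a set $\cB'$ of the same kind. This gives
$$\Big\|\int c(\xi)\alpha_{g,\xi}\,d\xi\Big\|^2\lle\int_{\cB'}\int_{\Omega_{S_1}}|\varphi_c(gn(Tz)a(\tau)h)|^2\,dh\,dz .$$
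So, up to a factor $\lle1$, the Gram kernel is dominated as a positive operator by the kernel $\int_{\cB'}\Theta_{\xi,\xi'}(ga(\tau)n(Tz/\tau))\,dz$, where
$$\Theta_{\xi,\xi'}(g)=\int_{\Omega_{S_1}}\varphi^1(gh\bar n(\xi))\,\overline{\varphi^1(gh\bar n(\xi'))}\,dh .$$
This is a right $K_{S_1}$-invariant function on $X$. The Hilbert--Schmidt norm is monotone on positive operators, so Lemma \ref{Gap} gives
\begin{equation}\label{Split}
\int_X\|\varrho_g\|_{\HS}^2\,dg\lle\iint\Big(\|\pr\Theta_{\xi,\xi'}\|^2+(M_1/Q_1)^{1-2\theta}\|\Theta_{\xi,\xi'}\|^2\Big)d\xi\,d\xi' .
\end{equation}

\emph{Step 2: the second term.} Put $\mathcal A(g)=\int_\Omega|\varphi^2(gh)|^2dh$. By Cauchy--Schwarz,
$$\iint|\Theta_{\xi,\xi'}(g)|^2d\xi\,d\xi'\le\Big(\int\Theta_{\xi,\xi}(g)\,d\xi\Big)^2\lle\mathcal A(g)^2 .$$
By \eqref{Cover}, $\mathcal A\lle\hgt$. Since $\hgt(gh)\asymp\hgt(g)$ for $h\in\Omega$, Lemma \ref{Cusp} yields
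$$\int_X\mathcal A^2\lle\int_X\mathcal A\,\hgt\ll\int_X|\varphi^2|^2\hgt\lle1 .$$

\emph{Step 3: the first term.} The inner product of $\Theta_{\xi,\xi'}$ with $\mu\circ\det$ is a bounded multiple of $\langle\bar n(\xi)\varphi^1,(\mu\circ\det)\bar n(\xi')\varphi^1\rangle$. It vanishes unless $\Pi\otimes\mu\simeq\Pi$, which holds for at most four characters $\mu$ \cite{LL}.

Let $\mathcal R=\int\langle\,\cdot\,,\bar n(\xi)\varphi^1\rangle\bar n(\xi)\varphi^1d\xi$. The mean square of the last inner product is $\tr(\mathcal R\mu\mathcal R\mu)\le\tr\mathcal R^2$, where $\mu$ acts by multiplication by $\mu\circ\det$. Since $\|W_v\|\asymp1$ for $v\in S_2$, Plancherel's formula gives
$$\tr\mathcal R^2\lle\prod_{v\in S_2}\int_{F_v}|\langle\bar n(\xi)W_v,W_v\rangle|^2d\xi\lle\prod_{v\in S_2}\int|W_v(a(y)w)|^4\frac{d^\times y}{|y|}.$$
At an infinite place, the local factor is $O(1/N_v)$ by Lemma \ref{New}. At a finite place, $|W_v(a(y)w)|=|\widetilde W_v(a(y/\nu_v))|$, where $\widetilde W_v$ is the normalized newvector of $\widetilde\Pi_v$. So the local factor is
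$$\le N_v^{-1}\sum_{j\ge0}(j+1)^4q^{-j(1-4\theta)}\ll N_v^{-1}.$$
Thus the first term in \eqref{Split} contributes $\lle1/N$, and the lemma is proved.
\end{proof}

\subsection{Conclusion of the Proof}

The measure on $X$ is right invariant, so
$$\|\cF\|^2\asymp\int_X\iint\big|\rho_0(x)\cF(gn(Tx)\bar n(\xi))\big|^2dx\,d\xi\,dg=\int_X\int\|\cM_{\beta_{g,\xi}}\alpha_{g,\xi}\|^2d\xi\,dg,$$
where $\beta_{g,\xi}(u)=E(gn(Tu)\bar n(\xi))$.

The function $\beta_{g,\xi}$ depends only on the archimedean part of $\xi$. Multiply it by a fixed smooth cutoff equal to $1$ on the range of $\xi$, and expand in a Fourier series. The derivative bounds for $E$ give
$$\beta_{g,\xi}=\sum_je_j(\xi)\beta_{g,j},\qquad|e_j(\xi)|=1,\qquad|\beta_{g,j}(u)|\le c_j\hgt(gn(Tu))^{1/2+\epsilon},$$
with $\sum_jc_j\ll_\epsilon1$. By \eqref{Poisson}, $\hgt(gn(Tu))\lle Q_1\hgt(ga(T))$. We also have
$$\int\|\cM_\beta\alpha_{g,\xi}\|^2d\xi=\tr(\cM_\beta^*\cM_\beta\varrho_g)$$
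for any $\beta$ independent of $\xi$. The triangle inequality and Lemma \ref{Sing} therefore give
$$\|\cF\|^2\ll_\epsilon(MQ)^{O(\epsilon)}\int_X\Big(Q_1^{-2}\hgt(ga(T))^{1+2\epsilon}\tr\varrho_g+Q_1^{-3/2}\hgt(ga(T))^{2\epsilon}\|\varrho_g\|_{\HS}\Big)dg .$$
For the first term, apply Lemma \ref{Cusp} to the vectors $a(T)^{-1}n(Tz)\bar n(\xi)\varphi$. For the second, use Cauchy--Schwarz, the bound $\int_X\hgt^{4\epsilon}\ll1$, and Lemma \ref{Gram}. We obtain
$$\|\cF\|^2\lle Q_1^{-2}+Q_1^{-3/2}\Big(N^{-1/2}+(M_1/Q_1)^{1/2-\theta}\Big).$$
The first term is absorbed by the last. This proves \eqref{GlobalGoal}, and with it Proposition \ref{Est} and Theorem \ref{Main}. \qed

\end{document}
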